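# Infinity-harmonic functions in three dimensions are $C^{1,\alpha}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an interior $C^{1,\alpha}$ estimate for $\infty$-harmonic functions in $\mathbb R^3$. We also prove that $|Du|^{1/2}\in W^{1,2}_{\rm loc}$, by an estimate for $p$-harmonic functions that is uniform as $p\to\infty$. Both results come from nonlinear Miranda–Talenti identities.

## 1. Introduction

A continuous function is *$\infty$-harmonic* if it is a viscosity solution of $\Delta_\infty u=\langle D^2u\,Du,Du\rangle=0$. The main regularity problem for this equation is whether $Du$ is continuous.

**Previous results.**

- In the plane, Savin [Sav] proved $C^1$ regularity, Evans and Savin [ESa] proved $C^{1,\alpha}$ regularity, and Xu [X] obtained the exponent $1/3$. Koch, Zhang and Zhou [KZZ] proved that $|Du|^\gamma\in W^{1,2}_{\rm loc}$ for all $\gamma>0$.
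- For $n\ge3$, Evans and Smart [ESm] proved everywhere differentiability. We know of no earlier proof of continuity of $Du$, or of $W^{1,2}$ regularity of $|Du|$, in any dimension $n\ge3$.
- For finite $p$, the estimates of [DPZZ, Sar] give $|Du|^\gamma\in W^{1,2}_{\rm loc}$ in $\mathbb R^3$ when $\gamma>(p-1)/4$. Three-dimensional estimates for every finite $p>2$, based on the curvature of level surfaces, appear in a manuscript of Jin (as reported in [K]) and in [S].

**New results.**

**Theorem 1.** There are absolute constants $\alpha>0$ and $C$ such that every bounded $\infty$-harmonic function in $B_1\subset\mathbb R^3$ satisfies
$$\|Du\|_{C^{0,\alpha}(B_{1/2})}\le C\operatorname{osc}_{B_1}u .$$
In particular, $\infty$-harmonic functions on $\mathbb R^3$ with linear growth are affine.

**Theorem 2.** There is an absolute constant $C$ such that, if $2\le p\le\infty$ and $u$ is $p$-harmonic in $B_{2r}\subset\mathbb R^3$, then $|Du|^{1/2}\in W^{1,2}_{\rm loc}$ and
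$$\int_{B_r}\big|D|Du|^{1/2}\big|^2\le \frac C{r^2}\int_{B_{2r}}|Du| .$$
If $p=\infty$, then also $Du\cdot D|Du|=0$ almost everywhere. Moreover, on any interior ball, the $p$-harmonic functions with the boundary values of $u$ converge to $u$ strongly in $W^{1,s}_{\rm loc}$ as $p\to\infty$, for every $s<\infty$.

The exponent $\alpha$ is not explicit, and we do not treat $n\ge4$.

**Method.** We use the main idea of Miao, Peng and Zhou [MPZ], which builds on [CM, DPZZ, Sar]. For a non-divergence equation, they bound a quadratic expression in the Hessian by the divergence of a weighted Miranda–Talenti field $|Du|^{2\gamma}(D^2u\,Du-\Delta u\,Du)$, and then estimate the flux. For $n\ge3$, every fixed weight leaves their admissible range as $p\to\infty$.

We give up control of the full Hessian and keep only $D|Du|$. In dimension three, the term with the wrong sign is then a divergence (Section 3) or a Gauss–Bonnet integrand (Section 6). The flux still contains uncontrolled second derivatives, and a second integration by parts removes them.

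For Theorem 1 we apply this to the equation that governs $u$ in thin tubes. The resulting energy bound and the logarithmic capacity of a curve show that the slope of an $\epsilon$-flat solution drops by at most $C\epsilon N^{2/3}$ over $N$ dyadic scales. Since this is $o(N)\epsilon$, flatness improves at one of these scales.

Throughout, $C$ denotes an absolute constant and $\langle f\rangle_U$ is the mean of $f$ on $U$.

## 2. Comparison with cones

In Sections 2–5 we write $z=(x,t)\in\mathbb R^2\times\mathbb R$, $e=(0,0,1)$, $\nabla=D_x$ and $\mathcal C_r=\{|x|<r,\ |t|<r\}$. Let $T(\xi,r,\rho)$ be the open cylinder centred at $0$ with axis $\xi\neq0$, half-length $r$ and radius $\rho$.

We call $u$ **$(\epsilon,r,\xi)$-flat** if it is $\infty$-harmonic near the closure of $T(\xi,r,\sqrt\epsilon\, r)$ and
$$|u(z)-u(0)-\xi\cdot z|\le\epsilon r|\xi|\quad\text{in }T(\xi,r,\sqrt\epsilon\, r).$$

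We use the following consequence of comparison with cones [CEG]. Let $U$ be bounded and open, and let $u$ be $\infty$-harmonic near $\overline U$ and differentiable at $z_0\in U$. Then there are $y_\pm\in\partial U$ with
$$\pm(u(y_\pm)-u(z_0))\ge|Du(z_0)|\,|y_\pm-z_0|.\tag{2.1}$$

**Lemma 2.1.** Let $u$ be $\infty$-harmonic near the closure of $T=T(e,1,\sqrt\epsilon)$, with $\operatorname{osc}_T(u-t)\le2\epsilon$. Then $u$ is $(1+8\epsilon)$-Lipschitz in $\frac12T$.

*Proof.* Apply (2.1) with $U=T$ and $z_0\in\frac12T$, and write $y_+-z_0=(x,t)$. Then $u(y_+)-u(z_0)\le t+2\epsilon$. If $|t|\ge\frac12$, this is at most $(1+4\epsilon)|t|$. Otherwise $|x|\ge\frac12\sqrt\epsilon$, and it is at most $|t|+4\sqrt\epsilon|x|\le\sqrt{1+16\epsilon}\,|(x,t)|$. ∎

**Lemma 2.2.** Let $0<\delta\le1$, $d_\pm=|y_\pm-z_0|\in[r/2,2r]$ and $|z-z_0|\le r/4$. Suppose that $f(z_0)=0$, that $\pm f(y_\pm)\ge(1-\delta)d_\pm$, and that
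$$|f(a)-f(b)|\le|a-b|+\delta r\quad\text{for }a,b\in\{y_+,y_-,z\}.$$
Put $e_\pm=\pm(y_\pm-z_0)/d_\pm$ and write $z-z_0=se_++z^\perp$ with $z^\perp\perp e_+$. Then
$$|f(z)-s|\le4|z^\perp|^2/r+C\delta r .$$

*Proof.* We have $|y_+-y_-|\ge d_++d_--C\delta r$ and
$$|y_+-y_-|^2=(d_++d_-)^2-d_+d_-|e_+-e_-|^2.$$
Hence $|e_+-e_-|^2=2(1-e_+\cdot e_-)\le C\delta$. The inequality $\sqrt{a^2+b^2}\le a+b^2/(2a)$ now gives
$$|y_\pm-z|\le d_\pm\mp s+4|z^\perp|^2/r+C\delta r .$$
Insert this in $f(y_+)-|y_+-z|-\delta r\le f(z)\le f(y_-)+|y_--z|+\delta r$. ∎

## 3. Estimates for the thin-tube equation

If $u(\sqrt\epsilon\,x,t)=t+\epsilon v(x,t)$, then $\Delta_\infty u=0$ becomes
$$(1+\epsilon v_t)^2v_{tt}+2(1+\epsilon v_t)\nabla v\cdot\nabla v_t+\langle\nabla^2v\,\nabla v,\nabla v\rangle=0.\tag{3.1}$$
In this section $0<\kappa\le1$, and $v$ is a smooth solution of the regularized limit equation
$$v_{tt}+2\nabla v\cdot\nabla v_t+\langle\nabla^2v\,\nabla v,\nabla v\rangle+\kappa\Delta_xv=0\quad\text{in }\mathcal C_{1/2},\tag{3.2}$$
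with $|v|\le2$. All constants are independent of $\kappa$. Put
$$q=\nabla v,\quad A=\nabla^2v,\quad H=\operatorname{tr}A,\quad E=v_t+\tfrac12|q|^2,\quad\mathcal D=\partial_t+q\cdot\nabla .$$
Then
$$\mathcal Dq=q_t+Aq=\nabla E,\qquad\mathcal DE=-\kappa H.\tag{3.3}$$

The first lemma is a variant of the flatness estimate of [ESm].

**Lemma 3.1.** We have $G:=v_t+\frac34|q|^2\le C_0$ in $\mathcal C_{1/3}$, where $C_0$ is absolute.

*Proof.* Let
$$Lf=f_{tt}+2q\cdot\nabla f_t+\langle\nabla^2f\,q,q\rangle+\kappa\Delta_xf+2\nabla E\cdot\nabla f,\qquad\Gamma(f)=(\mathcal Df)^2+\kappa|\nabla f|^2 .$$
Differentiating (3.2) shows that $L$ annihilates the first derivatives of $v$. Since $G=E+\frac14|q|^2$, (3.3) gives
$$LG=\tfrac32(|\nabla E|^2+\kappa|A|^2),\qquad Lv=2q\cdot\nabla E=4\mathcal DG+4\kappa H .$$
Also $\Phi:=\mathcal Dv=G+\frac14|q|^2$.

Fix $\zeta\in C_c^\infty(\mathcal C_{1/2})$ with $0\le\zeta\le1$ and $\zeta=1$ on $\mathcal C_{1/3}$. For $0<\delta<1$, consider a positive maximum of $\zeta^2\exp(\delta v^2)G$. At that point $G\le\Phi$, $|q|^2\le4\Phi$, $D\log G=-2D\log\zeta-2\delta vDv$, and
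$$0\ge LG/G-\Gamma(\log G)+2L\log\zeta+2\delta\Gamma(v)+2\delta vLv .$$
Put $R=(1+\Phi)/\zeta^2$. The first-order condition and Young's inequality give
$$\Gamma(\log G)\le C\delta^2\Gamma(v)+CR,\qquad 2|L\log\zeta|\le|\nabla E|^2/G+CR,$$
$$2\delta|vLv|\le C\delta G\big(\delta\Phi+(1+|q|)/\zeta\big)+C\kappa|A|\le C\delta^2\Phi^2+\kappa|A|^2/G+CR .$$
Thus $2\delta\Gamma(v)\le C\delta^2\Gamma(v)+CR$. For a small absolute $\delta$, this gives $\Phi^2\le CR$. Hence $\zeta^2G\le\zeta^2\Phi\le C$ at the maximum. ∎

Set $Z=C_0+1-E$ and $V=(C_0+1)t-v$. In $\mathcal C_{1/3}$ we then have
$$Z\ge1+\tfrac14|q|^2,\qquad V_t=Z+\tfrac12|\nabla V|^2\in[Z,3Z],\qquad\int_{\mathcal C_{1/3}}Z\le C.\tag{3.4}$$
The last bound follows by integrating $V_t$ in $t$. Put $Q=|\nabla E|^2+\kappa H^2$. By (3.3),
$$|\nabla Z|\le Q^{1/2},\qquad|Z_t|\le3Z^{1/2}Q^{1/2}.\tag{3.5}$$

**Lemma 3.2.** $\int_{\mathcal C_{1/4}}Q\le C$.

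*Proof.* **Step 1: a Miranda–Talenti identity.** Here div acts in $x$. Let $\hat A=HI-A$, a matrix with divergence-free rows. Direct differentiation and (3.3) give
$$\partial_t(q\cdot\nabla E)-\operatorname{div}(E_t\,q)=q_t\cdot\nabla E-HE_t=Q+\hat Aq\cdot\nabla E,$$
$$\partial_t(q\cdot\hat Aq)-\operatorname{div}\big(|q|^2q_t-(q\cdot q_t)q\big)=3\hat Aq\cdot q_t .$$
Because $x\in\mathbb R^2$, we have $A\hat A=(\det A)I$. Therefore
$$\hat Aq\cdot\nabla E=\hat Aq\cdot q_t+|q|^2\det A,\qquad\operatorname{div}(|q|^2\hat Aq)=4|q|^2\det A .$$
Combining these identities,
$$Q=\partial_t\Big(q\cdot\nabla E-\tfrac13q\cdot\hat Aq\Big)+\operatorname{div}\Big(-E_tq+\tfrac13\big(|q|^2q_t-(q\cdot q_t)q\big)-\tfrac14|q|^2\hat Aq\Big).\tag{3.6}$$

**Step 2: removing $A$ from the flux.** Substitute $q_t=\nabla E-Aq$ and $E_t=-\kappa H-q\cdot\nabla E$. Each of the three components of the flux in (3.6) takes the form
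$$P(q):A+O\big((1+|q|^2)Q^{1/2}\big),$$
where $P$ is a fixed symmetric $2\times2$ matrix polynomial of degree at most $3$.

Identify $\mathbb R^2$ with $\mathbb C$. Integrating monomials, choose a polynomial $\Psi$ of degree at most $4$ with $\partial_{\bar q}\Psi=\frac12(P_{11}-P_{22})+iP_{12}$. This says that $P=\operatorname{sym}D\Psi+\psi I$ for a scalar polynomial $\psi$ of degree at most $3$. By (3.3),
$$P(q):A=\operatorname{div}\big(\Psi(q)+\psi(q)q\big)+\partial_t\big(\psi(q)\big)-D\psi(q)\cdot\nabla E .$$
Test (3.6) with the square of a cutoff function, and integrate these terms by parts once more. Write $J(r)=\int_{\mathcal C_r}Q$. Young's inequality and $1+|q|^4\le CZ^2$ give
$$J(r)\le\frac C{(R-r)^2}\int_{\mathcal C_R}Z^2\qquad(\tfrac14\le r<R\le\tfrac13).$$

**Step 3: absorption.** Let $m(t)=\int_{|x|<R}Z\,dx$ for $|t|<R$. By (3.4) and (3.5), $\int m\le C$ and $\sup m\le C(1+J(R)^{1/2})$. Nash's inequality on a disc gives $\int Z^2dx\le Cm\,(\|\nabla Z\|_{L^2_x}+m)$. Hence
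$$\int_{\mathcal C_R}Z^2\le C(1+J(R))^{3/4}.$$
So $J(r)\le\frac12J(R)+C(R-r)^{-8}$. Since $J(1/3)$ is finite, the standard iteration lemma finishes the proof. ∎

**Proposition 3.3.** For $z\in\overline{\mathcal C_{1/16}}$ and $0<h\le1/16$,
$$v(z+he)-v(z)\ge-Ch\log^{2/3}(1/h).$$

*Proof.* We bound $M=(V(z+he)-V(z))/h\ge1$. Since $M\le C/h$, we may assume that $h$ is small. Then $\ell:=\sqrt M\,h\in[h,C\sqrt h]$ is also small.

The difference of two solutions of (3.2) satisfies the maximum principle. So for $1\le i\le k:=\lfloor1/(16\ell)\rfloor$ there is $z_i\in\partial\mathcal C_{1/16+i\ell}$ with
$$V(z_i+he)-V(z_i)\ge Mh .$$
Since $V_t\ge\frac12|\nabla V|^2$, the function $V$ decreases by at most $|y|^2/(2h)$ along a segment with displacement $(y,h)$. Therefore, for $|y|\le\ell/2$,
$$V(z_i+(y,2h))-V(z_i+(y,-h))\ge\tfrac34Mh .$$
By (3.4), $\langle Z\rangle_{P_i}\ge M/12$, where $P_i=z_i+\{|x|<\ell/2,\ -h<t<2h\}$.

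Now use the stretched coordinates $(x,\sqrt M\,t)$, and let $F=(1+Z/M)^{1/2}$. On the image of $\mathcal C_{1/4}$, (3.4), (3.5) and Lemma 3.2 give
$$|DF|\le CQ^{1/2}/M,\qquad\int|DF|^2\le CM^{-3/2},\qquad\int(F-1)\le CM^{-1/2}.$$
In these coordinates $P_i$ has fixed shape and size $\ell$, and $|z_i-z_j|\ge|i-j|\ell$. The balls $B^i=B_{1/8}(z_i)$ lie in the image of $\mathcal C_{1/4}$. Let $K_i(y)=(|y-z_i|+\ell)^{-2}$. Poincaré's inequality on $P_i$ and on dyadic balls about $z_i$ gives
$$\sqrt{13/12}\le\langle F^2\rangle_{P_i}^{1/2}\le\langle F\rangle_{B^i}+C\int_{B^i}K_i|DF|+C\Big(\frac1\ell\int_{P_i}|DF|^2\Big)^{1/2}.$$

Average over $i$. The sets $P_i$ have bounded overlap. Also $\int_{\mathbb R^3}K_iK_j\le C/(|z_i-z_j|+\ell)$, so
$$\Big\|\frac1k\sum_iK_i\Big\|_2^2\le\frac C{k^2}\sum_{i,j}\frac1{\ell(1+|i-j|)}\le C\log(1/h).$$
We obtain
$$\sqrt{13/12}\le1+CM^{-1/2}+CM^{-3/4}\log^{1/2}(1/h).$$
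Thus $M\le C\log^{2/3}(1/h)$. ∎

## 4. Passage to flat $\infty$-harmonic functions

We use the familiar scheme of a Harnack inequality followed by compactness.

**Lemma 4.1.** Let $\eta=10^{-5}$ and $0<\epsilon\le\eta$. If $v$ is a viscosity solution of (3.1) near $\overline{\mathcal C_1}$ and $\operatorname{osc}_{\mathcal C_1}v\le2$, then $\operatorname{osc}_{\mathcal C_\eta}v\le2(1-\eta)$.

*Proof.* Assume $0\le v\le2$. Lemma 2.1 gives, in $\mathcal C_{1/2}$ and for $t>s$,
$$v(x,t)-v(y,s)\le8(t-s)+|x-y|^2/(t-s).$$
If $v\le1$ on $\mathcal C_\eta$, we are done. Otherwise, with $a=1/50$, this inequality gives $v(y,-a)\ge\frac12$ for $|y|\le a$.

On $U=\{|x|<a,\ -a<t<2a\}$ let $\varphi=(2a-t)^2/16-|x|^2$. The left side of (3.1) for $\varphi$ equals $(1+\epsilon\varphi_t)^2/8-8|x|^2>0$, and $\varphi\le v$ on $\partial U$. Hence $v\ge\varphi$ in $U$, and so $v\ge2\eta$ on $\mathcal C_\eta$. ∎

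**Proposition 4.2.** There is an absolute $C_1$ with the following property. For each $h_*\in(0,1/16)$ there is $\epsilon_*>0$ such that, if $u$ is $(\epsilon,1,e)$-flat with $\epsilon\le\epsilon_*$ and $u(0)=0$, then
$$u(he)/h\ge1-C_1\epsilon\log^{2/3}(1/h_*)\qquad(h_*\le|h|\le1/16).$$

*Proof.* Take any sequence of such functions $u_k$ with $\epsilon_k\to0$. The corresponding solutions $v_k$ of (3.1) satisfy $|v_k|\le1$ in $\mathcal C_1$.

The rescaling $v\mapsto\omega^{-1}v(\sqrt{\omega\tau}\,x,\tau t)$ replaces $\epsilon$ by $\epsilon\omega/\tau$ in (3.1). Suppose the oscillation of $v_k$ on a cylinder $z+\{|x|<\sqrt{\omega\tau},\ |t|<\tau\}\subset\mathcal C_1$ is at most $2\omega$, and $\epsilon_k\omega/\tau\le\eta$. By Lemma 4.1, the same oscillation bound holds with $(\omega,\tau)$ replaced by $((1-\eta)\omega,\eta^2\tau)$.

The number of permitted iterations tends to infinity with $k$. So a subsequence of $v_k$ converges locally uniformly. Its limit $v$ is a viscosity solution of (3.1) with $\epsilon=0$.

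This limit equation has a comparison principle. Indeed, adding $\sigma t^2$ to a subsolution increases the left side by exactly $2\sigma$. The operator is continuous, degenerate elliptic, and depends only on the derivatives. Hence comparison for strict subsolutions [CIL, §5.C] applies, and we let $\sigma\downarrow0$.

Let $B=B_{9/10}$, so that $\mathcal C_{1/2}\Subset B\Subset\mathcal C_1$. Choose a smooth $g$ with $|g-v|\le\delta<1$ on $\partial B$. Equation (3.2) is elliptic, affine functions solve it, and derivatives of solutions satisfy the maximum principle. The bounded slope condition for $g$ therefore gives an a priori gradient bound independent of $\kappa$. By [GT, Theorem 13.8], (3.2) has a smooth solution $v^\kappa$ in $B$ with boundary values $g$, and $|v^\kappa|\le2$.

As $\kappa\to0$, a subsequence of $v^\kappa$ converges uniformly to a solution of the limit equation. By comparison, this solution is within $\delta$ of $v$. Letting $\delta\to0$ shows that $v$ satisfies Proposition 3.3.

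By uniform convergence, $v_k$ satisfies the same estimate for $h\ge h_*$ and large $k$, with twice the constant. Applied at $z=0$ and $z=-he$, this excludes any sequence of counterexamples. ∎

## 5. Proof of Theorem 1

**Proposition 5.1.** There are absolute $\epsilon_0,\theta>0$ with the following property. If $u$ is $(\epsilon,r,\xi)$-flat and $\epsilon\le\epsilon_0$, then $u$ is $(\epsilon/2,r',\xi')$-flat for some $r',\xi'$ with
$$\theta r\le r'\le r/10,\qquad|\xi'-\xi|\le C\sqrt\epsilon\,|\xi| .$$

*Proof.* Normalize $r=1$, $\xi=e$ and $u(0)=0$. We first fix a large absolute integer $N$ and then take $\epsilon_0$ small. For $1\le j\le N+1$ put
$$\vartheta=N\sqrt\epsilon,\quad r_j=N^{-2j},\quad T_j=T(e,r_j,\vartheta r_j),\quad S_j=\|Du\|_{L^\infty(T_j)}.$$
We have $C_1\log^{2/3}(1/r_{N+1})\le N^{3/4}$. Proposition 4.2 therefore gives
$$u(he)/h\ge1-N^{3/4}\epsilon\qquad(r_{N+1}\le|h|\le1/16).\tag{5.1}$$
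Together with Lemma 2.1, this yields
$$1+8\epsilon\ge S_1\ge\dots\ge S_{N+1}\ge1-N^{3/4}\epsilon.$$
Hence $S_j-S_{j+1}\le2N^{-1/4}\epsilon$ for some $j\le N$. Choose a point of differentiability $z_0\in T_{j+1}$ with
$$|Du(z_0)|\ge(1-\delta)S_j,\qquad\delta=4N^{-1/4}\epsilon.$$
Let $y_\pm\in\partial T_j$ be given by (2.1). Dilate $u$ and the variables so that $r_j=1$.

*The points $y_\pm$ lie on the ends of $T_j$.* Compare $u(z)$ with $u(\pm10e)$, using (5.1) and Lemma 2.1. This gives
$$|u-t|\le\vartheta^2/18+CN^{3/4}\epsilon\le\vartheta^2/16\quad\text{on }\overline{T_j}.$$
Write $y_+-z_0=(x,t)$ and $d=|(x,t)|\le1.1$. Then (2.1) gives
$$d-t\le\vartheta^2/8+CN^{3/4}\epsilon\le\vartheta^2/7.$$
Hence $|x|^2\le2d(d-t)\le\vartheta^2/3$, so $y_+$ is not on the lateral boundary. Thus $d\ge0.9$, and $e_+=(y_+-z_0)/d$ satisfies $|e_+-e|\le\vartheta$. The same argument applies to $y_-$.

*The new cylinder.* Let $T'=T(e_+,\frac1{10},\frac1{10}\sqrt{\epsilon/2})\subset T_j$. The distance from the origin to the line $z_0+\mathbb Re_+$ is at most $2\sqrt\epsilon/N$. Apply Lemma 2.2 to the function $(u-u(z_0))/S_j$, which is $1$-Lipschitz on $\overline{T_j}$, at $z\in T'$ and at $0$. For large $N$ we get
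$$\frac{|u(z)-S_je_+\cdot z|}{S_j}\le\frac4{100}\cdot\frac\epsilon2+CN^{-1/4}\epsilon\le\frac1{10}\cdot\frac\epsilon2 .$$
This is the assertion, with $\xi'=S_je_+$ and $r'=r_j/10$. ∎

Suppose $u$ is $(\epsilon_0,r,\xi)$-flat. Iterating Proposition 5.1 gives triples $(\epsilon_k,r_k,\xi_k)$ with $\epsilon_k=2^{-k}\epsilon_0$. The slopes converge, with $|\xi_k-\xi_\infty|\le C2^{-k/2}|\xi|$. On the ball of radius $\rho_k=\sqrt{\epsilon_k}\,r_k$,
$$|u-u(0)-\xi_\infty\cdot z|\le C2^{-k/2}\rho_k|\xi|.$$
Since $\theta/2\le\rho_{k+1}/\rho_k\le1/10$, for every sufficiently small absolute $\alpha>0$ we obtain
$$|u(z)-u(0)-\xi_\infty\cdot z|\le C|\xi|\,r^{-\alpha}|z|^{1+\alpha}\qquad(|z|\le\sqrt{\epsilon_0}\,r).\tag{5.2}$$

Now let $u$ be any function that is $\infty$-harmonic near $\overline{B_1}$, with $|Du|\le1$. For a small absolute $\lambda$, let $S_j=\|Du\|_{L^\infty(B_{\lambda^j})}$. Decrease $\alpha$ so that $1-\lambda^2\le\lambda^\alpha$. Let $j\ge0$ be the first index with $S_{j+1}>(1-\lambda^2)S_j$. Then $S_i\le\lambda^{i\alpha}$ for $i\le j$.

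If there is no such index, then $|u(z)-u(0)|\le C|z|^{1+\alpha}$. Otherwise choose a point of differentiability $z_0\in B_{\lambda^{j+1}}$ with $|Du(z_0)|\ge(1-\lambda^2)S_j$. By (2.1) on $B_{\lambda^j}$ and Lemma 2.2, there is $\xi$ with $|\xi|=S_j$ and
$$|u-u(0)-\xi\cdot z|\le C\lambda^{j+2}|\xi|\quad\text{on }B_{2\lambda^{j+1}}.$$
If $C\lambda\le\epsilon_0$, then $u$ is $(\epsilon_0,\lambda^{j+1},\xi)$-flat. Use (5.2) at small scales and $S_i\le\lambda^{i\alpha}$ at the remaining scales.

In both cases there is $\xi_\infty$ with
$$|u(z)-u(0)-\xi_\infty\cdot z|\le C|z|^{1+\alpha}\quad\text{in }B_1.$$
By (2.1), the gradient is bounded in the interior by the oscillation. After translation and scaling, the last estimate therefore holds uniformly at all points of $B_{1/2}$. This proves the $C^{1,\alpha}$ estimate. Applying it on $B_R$ and letting $R\to\infty$ gives the Liouville statement. ∎

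## 6. The weighted identity and Gauss–Bonnet

We turn to Theorem 2 and reset the notation. Points are now $x\in\mathbb R^3$, and $2\le p<\infty$.

For a smooth $v$ put $w=|Dv|$. Where $w>0$, let $\nu=Dv/w$ and write $D\log w=b+c\nu$ with $b\perp\nu$. Let $A$ be the restriction of $D^2v/w$ to $\nu^\perp$. Put $H=\operatorname{tr}A=\operatorname{div}\nu$, and let $K=\det A$ be the Gauss curvature of the level surface. Then
$$|D^2v|^2=w^2(|A|^2+2|b|^2+c^2),\qquad|A|^2=H^2-2K.$$
The Miranda–Talenti field $D^2v\,Dv-\Delta v\,Dv=w^2(b-H\nu)$ has divergence $|D^2v|^2-(\Delta v)^2$. Multiplying the field by $w^{s-2}$ gives
$$\operatorname{div}\big(w^s(b-H\nu)\big)=w^s\big(s(|b|^2-Hc)-2K\big).\tag{6.1}$$

The next lemma is standard (compare [KN]). We prove it to check that the constants do not depend on $p$.

**Lemma 6.1.** A $p$-harmonic function satisfies $|Du(x)|\le Cr^{-1}\operatorname{osc}_{B_r(x)}u$ and $\sup_{B_r}|Du|\le C\langle|Du|\rangle_{B_{2r}}$.

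*Proof.* Let $u>0$ near $\overline{B_1}$ and put $v=-\log u$. Then $H=(p-1)(w-c)$. The case $s=0$ of (6.1) becomes
$$\Delta\log w+(p-2)\big((\log w)_{\nu\nu}+|b|^2\big)=|A|^2+cH+(p-1)wc .$$
Let $d=1-|x|^2$. At a positive maximum of $wd$ we have $|b|,|c|\le2/d$ and $D^2\log w\le Cd^{-2}I$. Since $|A|^2\ge H^2/2$, we get $(p-1)(w-c)^2\le C(d^{-2}+w/d)$. So $wd\le C$, which gives the first bound.

The first bound and Morrey's inequality give $|Du(y)|\le C\langle|Du|^4\rangle_{B_s(y)}^{1/4}$. Apply this where $\operatorname{dist}(y,\partial B_{2r})^3|Du(y)|$ is maximal, with $s$ equal to half that distance. Since $|Du|\le8|Du(y)|$ on $B_s(y)$, the second bound follows. ∎

Until Section 8, **$u$ is $p$-harmonic in $B_{10}$ and $|Du|\le1$.** Let $v=v_\varepsilon$ solve
$$\operatorname{div}\big((|Dv|^2+\varepsilon)^{(p-2)/2}Dv\big)=0\quad\text{in }B_{19/2}$$
with boundary values $u$. These functions are smooth. By the uniform $C^{1,\alpha(p)}$ estimates of [D, T], they converge to $u$ in $C^1_{\rm loc}$, and smoothly on compact subsets of $\{Du\ne0\}$.

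Both $v$ and $u$ satisfy $H=-\lambda c$ for a function $\lambda\in[1,p-1]$, and $\lambda=p-1$ for $u$. For either function define, with value zero on $\{w=0\}$,
$$\mathcal E=w(|b|^2+\lambda c^2)\ge|Dw|^2/w,\qquad\mathcal H=|D^2v|^2/w,\qquad X=w(b-H\nu).$$
By (6.1) with $s=1$,
$$\mathcal E=2wK+\operatorname{div}X,\qquad\mathcal H\le p\,\mathcal E+\operatorname{div}X.\tag{6.2}$$

These relations hold in distributions across $\{w=0\}$ whenever $\mathcal H\in L^1_{\rm loc}$. Indeed, a cutoff $\chi(w/\delta)$ produces an error of at most $C\int_{\delta<w<2\delta}\mathcal H$, which tends to zero.

For $v_\varepsilon$ this integrability is automatic. The function $w_\delta=(w^2+\delta^2)^{1/2}$ satisfies
$$\Delta w_\delta\ge w^2(|A|^2+|b|^2)/w_\delta-|D\Delta v|.$$
Test this inequality, let $\delta\to0$, and use $|c|\le|H|$.

### Level surfaces in a box

The use of Gauss–Bonnet on level surfaces follows Stern [St]. Let $Q$ be a rectangular box compactly contained in $B_{19/2}$. For almost every $t$, the set $\Sigma_t=\{v=t\}\cap\overline Q$ is a smooth surface with corners, transverse to the faces and edges.

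By the maximum principle, $\Sigma_t$ has no closed component. Its Euler characteristic is therefore at most the number of its boundary curves. Each of these either meets an edge or lies in an open face $F$. Let $N_F(t)$ count the curves lying in $F$.

Let $e$ be the outer normal of $F$. Write $\nu=\cos\theta\,e+\sin\theta\,n$, where $n\perp e$ is a unit vector and $0<\theta<\pi$, and put $\tau=e\times n$. The geodesic curvature of $\partial\Sigma_t$ in $F$ is $-\cos\theta\,v_{\tau\tau}/(w\sin\theta)$. Put $G_e=\cos\theta\,v_{\tau\tau}$, with value zero where $e\times Dv=0$. Gauss–Bonnet and the coarea formula give
$$\int_QwK\le\sum_F\Big(\int_FG_e+2\pi\int N_F(t)\,dt\Big)+3\pi\int_{\rm edges}w.\tag{6.3}$$

We first recover a bound for fixed $p$, of the kind cited in the introduction. A closed plane curve has total absolute curvature at least $2\pi$, so $2\pi\int N_F\,dt\le\int_F|D^2v|$. Let $\phi=(1-10|x-x_0|_\infty)_+^2$ with $x_0\in B_9$. This is an average of indicator functions of cubes. For small $\varepsilon$, (6.2) and (6.3) give
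$$\int\phi\mathcal H\le Cp\Big(1+\int|D\phi||D^2v|\Big)\le Cp\Big(1+\Big(\int\phi\mathcal H\Big)^{1/2}\Big).$$
Hence
$$\int_{B_9}\mathcal H\le Cp^2\tag{6.4}$$
for $v_\varepsilon$, and then for $u$ by Fatou's lemma. By weak compactness, $Du$ and $V=w^{-1/2}Du$ belong to $W^{1,2}(B_9)$. Moreover $|DV|^2\le\mathcal H$ and $4|D\sqrt w|^2\le\mathcal E$.

For the function $u$, put $\mu=1+\int_{B_9}\mathcal E$. The identity $X=2wb+wc\nu-\operatorname{div}(w\,\nu\otimes\nu)$ shows that
$$\Big|\int X\cdot D\phi\Big|\le C\int\big(|Dw||D\phi|+w|D^2\phi|\big)\tag{6.5}$$
for test functions $\phi$. Hence (6.2) gives, for $u$,
$$\int_{B_8}\mathcal H\le Cp\mu.\tag{6.6}$$

### A flux estimate independent of $p$

For $f=u$ or $v$, let $L_{x,\ell}$ be the $L^2(B_\ell(x))$ projection of $f$ onto affine functions. Let $\xi=\xi_{x,\ell}$ be its gradient, and set
$$\beta=\ell^{-1}\|f-L_{x,\ell}\|_{L^\infty(B_\ell(x))},\qquad\mathcal B(x,\ell)=\frac{\beta^3}{(|\xi|+\beta)^2},$$
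with $0/0=0$.

**Lemma 6.2.** $\mathcal B(x,\ell)\le C\ell^2\langle\mathcal H\rangle_{B_\ell(x)}$.

*Proof.* Scale to $\ell=1$. Write $Df=|V|V$, and let $J=\langle\mathcal H\rangle$, $\bar V=\langle V\rangle$ and $\xi_0=|\bar V|\bar V$. Then
$$|Df-\xi_0|\le2|\bar V||V-\bar V|+|V-\bar V|^2.$$
The inequalities of Hardy and Poincaré give $\int|V(z)-\bar V|^2|y-z|^{-2}dz\le CJ$ for every $y$. The Riesz potential estimate for $f-\xi_0\cdot x$ therefore yields
$$\beta+|\xi-\xi_0|\le C(|\bar V|\sqrt J+J).$$
If $|\bar V|^2/J$ is large, then $|\xi|\ge|\bar V|^2/2$ and $\mathcal B\le\beta^2/|\xi|\le CJ$. Otherwise $\mathcal B\le\beta\le CJ$. ∎

**Proposition 6.3.** With the sum taken over dyadic $\ell\le4$, the function $u$ satisfies
$$\int_{B_1}\mathcal E\le C\mu^{1/2}+C\sum_\ell\frac1\ell\int_{B_4}\mathcal B(x,\ell)\,dx .$$

*Proof.* Average (6.3) over the boxes $O\prod_i(-a_i,a_i')$. Here $O\in SO(3)$ is uniformly distributed, and the $a_i,a_i'$ are independent with a fixed smooth density supported in $(1,2)$.

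The average $\phi$ of their indicator functions is smooth, equals $1$ on $B_1$, and is supported in $B_4$. For fixed $O$, the average of an integral over one face is a volume integral against a function $\psi\in C_c^\infty(B_4)$ with bounded $C^1$ norm. The normal $e$ of that face is uniformly distributed on $S^2$.

*The terms $G_e$.* Define
$$\Phi_e=w\big(\sin\theta\cos\theta\,n+(\log\sin\theta-\sin^2\theta)\,e\big),\qquad\sigma=\cos\theta\,n-\sin\theta\,e .$$
As a function of $Dv$, the field $\Phi_e$ has directional derivatives $\cos\theta\,\tau$, $\ (\cos2\theta/\sin\theta)\,\nu$ and $\Phi_e/w$ in the directions $\tau$, $\sigma$ and $\nu$. Since $D^2v\,\nu=Dw$,
$$\operatorname{div}\Phi_e=G_e+\Big(\frac{\cos2\theta}{\sin\theta}\sigma+\frac{\Phi_e}w\Big)\cdot Dw .$$
The function $1/\sin\theta$ is integrable on $S^2$. So this identity holds in distributions for almost every $e$: replace $\log\sin\theta$ by $\frac12\log(\sin^2\theta+\delta)$ and use dominated convergence. Integrating by parts against $\psi$ and averaging over $O$, these terms contribute at most $C\int_{B_4}(w+|Dw|)$.

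*The terms $N_F$.* To each curve counted by $N_F(t)$, assign the component of $F\setminus\{v=t\}$ adjacent to it from the inside. Distinct curves give distinct components, and $v=t$ on their boundaries.

Take a largest disc in such a component, with centre $z$ and radius $s$. Choose a dyadic $\ell$ with $\ell/4<s\le\ell/2$. Suppose, say, that $v>t$ on the disc, and let $x$ be any point of it. Then $L_{x,\ell}\ge t-\ell\beta$ on the disc. By maximality, $z$ is in the convex hull of the points where the disc touches $\{v=t\}$. Hence $L_{x,\ell}(z)\le t+\ell\beta$. It follows that
$$|e\times\xi|\le8\beta,\qquad|L_{x,\ell}(x)-t|\le3\ell\beta .$$
The discs are disjoint and have area at least $\pi\ell^2/16$. Integrating in $t$ gives
$$\int N_F\,dt\le C\sum_\ell\frac1\ell\int_F\beta\,\mathbf 1_{\{|e\times\xi|\le8\beta\}} .$$
The event $|e\times\xi|\le8\beta$ has probability at most $C\beta^2/(|\xi|+\beta)^2$. So these terms contribute at most $C\sum_\ell\ell^{-1}\int_{B_4}\mathcal B$.

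*The limit.* Combine these bounds with (6.2) and (6.5), and let $\varepsilon\to0$ with $p$ fixed. Lemma 6.2 and (6.4) give dominated convergence for the sum. Also $\int_{B_4}|Dw|$ converges, because (6.4) bounds the contribution of $\{w<\delta\}$ by $Cp\sqrt\delta$. Its limit is at most $C\mu^{1/2}$. Fatou's lemma handles the left side. ∎

## 7. Decay of the cubic flatness

**Proposition 7.1.** For dyadic $\ell\le4$, the function $u$ satisfies $\int_{B_4}\mathcal B(x,\ell)\,dx\le C\ell^{14/13}\mu$.

*Proof.* Since $\mathcal B\le C$, we may assume $\ell\le h_0$, where $h_0$ is a small absolute constant. If $p\le\ell^{-9/10}$, the claim follows from Lemma 6.2 and (6.6). So assume $p>\ell^{-9/10}$.

**Step 1: a maximal function.** For each dyadic $m\in[1,h_0/\ell]$ put
$$h=\ell m,\qquad r_*=h^{7/11},\qquad\rho_*=h^{8/11}.$$
Partition space into cubes of side $r_*/m$. On a cube meeting $B_4$, with centre $x'$, let $e$ be the direction of $\xi_{x',r_*/m}$, chosen arbitrarily if this vector vanishes. For $x$ in that cube, let $F_m(x)$ be the mean of $\mathcal E$ on $x+T(e,4r_*/m,\rho_*/m)$. On each cube this is a convolution, so $\int_{B_4}F_m\le C\mu$.

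Let $\mathcal M$ be the Hardy–Littlewood maximal operator, applied to functions restricted to $B_9$. Set
$$\Psi=1+\mathcal M\mathcal E+\sum_mF_m .$$
Its weak $L^1(B_4)$ norm is at most $C\mu\log(1/\ell)$. By (6.4), the set $\{\mathcal M(|D^2u|^2)>p^6\}$ has measure at most $Cp^{-4}\le C\ell^2$. We claim that at all other points of $B_4$,
$$\mathcal B(x,\ell)\le C(\ell^2\Psi(x))^{13/24}.\tag{7.1}$$
Kolmogorov's inequality then proves the proposition, because $13/12>14/13$.

Poincaré's inequality on dyadic balls gives
$$\big\langle|\sqrt w-\sqrt{w(x)}|^2\big\rangle_{B_r(x)}\le Cr^2\Psi(x)\qquad(r\le2).\tag{7.2}$$
Let $m\ge1$ be the least dyadic number with $\Psi(x)\le m^2w(x)$. If there is none, or if $\ell m>h_0$, then $w(x)\le C\ell^2\Psi(x)$. In that case (7.2) and Lemma 6.1 give $\mathcal B\le C\min(1,\ell^2\Psi(x))$, which implies (7.1).

In the remaining case $h=\ell m\le h_0$. Since $h^2\le4\ell^2\Psi(x)/w(x)$ and $w\le1$, it suffices to prove
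$$\mathcal B(x,\ell)\le Cw(x)h^{13/12}.\tag{7.3}$$

**Step 2: a lower bound for the slope.** We have $w(x)\ge m^{-2}\ge\ell^2\ge p^{-3}$. Let $r_1=p^{-7}$. The embedding $W^{2,2}\subset L^\infty$, applied on dyadic balls, gives on $B_{r_1}(x)$
$$|u(y)-u(x)-Du(x)\cdot(y-x)|\le Cr_1^2p^3\le Cr_1w(x)/p .$$
Compare $u$ with the $p$-harmonic function $|y-x|^{1-2/(p-1)}$ in punctured balls. For $\ell\le r\le1$ this yields
$$\max_{\partial B_r(x)}\pm(u-u(x))\ge(1-Cp^{-1}\log p)\,w(x)r\ge(1-h^{4/5})\,w(x)r .$$

Now replace $u$ by $y\mapsto m(u(x+y/m)-u(x))/w(x)$, and let $T=T(e,4r_*,\rho_*)$. For $r\le1$ we then have
$$\langle\mathcal E\rangle_{B_r}\le1,\qquad\langle\mathcal E\rangle_T\le1,\qquad\langle|w-1|\rangle_{B_r}\le Cr.$$
By Lemma 6.1, $w\le C$ in $B_1$, so $|Dw|^2+p|Du\cdot Dw|^2\le C\mathcal E$ there. For each $r\in[h,1]$ there are $y_\pm\in\partial B_r$ with
$$\pm u(y_\pm)\ge(1-h^{4/5})r.\tag{7.4}$$

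**Step 3: an upper bound along segments.** Let $T'=T(e',4r,\rho)\subset B_1$, where $|e'|=1$, $h\le\rho\le4r$ and $\langle|Dw|^2\rangle_{T'}\le C$. Let $y,z\in\frac12T'$ satisfy $|y-z|\le2|(y-z)\cdot e'|$. We claim that
$$|u(y)-u(z)|\le|y-z|+Cr\big(\rho\log(1/h)+r\langle|\partial_{e'}w|\rangle_{T'}\big).\tag{7.5}$$

Let $W(t)$ be the mean of $w$ on the cross-section at height $t$. Its mean over $|t|<\rho$ is $1+O(\rho)$. Hence
$$|W-1|\le C\rho+Cr\langle|\partial_{e'}w|\rangle_{T'}.$$
Translate the segment $[y,z]$ by vectors perpendicular to $e'$ of length less than $h^2$. This changes the endpoint values by $O(h^2)$. Integrate $w$ along the translates and average.

By the planar Poincaré inequality on dyadic discs, each resulting disc average differs from $W(t)$ by at most $C\log(1/h)$ times the $L^2$ norm of $Dw$ on the cross-section. The integral of these norms in $t$ is at most $Cr\rho$. This proves (7.5). The bound on $W$ and Poincaré's inequality on cross-sections also give $\langle|w-1|\rangle_{T'}\le Cr$.

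**Step 4: two applications of Lemma 2.2.** First take $r=(8r_*)^{2/3}$, $\rho=4r$ and arbitrary $e'$. By (7.4) and (7.5), Lemma 2.2 applies with $z_0=0$ and $\delta=Cr\log(1/h)$. It gives a unit vector $e_0$ with
$$|u-e_0\cdot y|\le C\beta_0r_*\quad\text{on }B_{8r_*},\qquad\beta_0=r_*^{1/3}\log(1/h).$$
The definition of $e$ implies $|e-e_0|\le C\beta_0$, so the same estimate holds with $e$. Consequently
$$\langle|Du-e|^2\rangle_T=\langle w^2-1\rangle_T+2\langle1-\partial_eu\rangle_T\le C\beta_0 .$$
Writing $\partial_ew=(e-Du)\cdot Dw+Du\cdot Dw$, we get
$$\langle|\partial_ew|\rangle_T\le C\sqrt{\beta_0}+Cp^{-1/2}\le Cr_*^{1/7}=C\rho_*/r_* .$$

Now take the points $y_\pm$ of (7.4) with $r=r_*$. They lie within $Cr_*\sqrt{\beta_0}<\rho_*/2$ of $\pm r_*e$. By (7.5) on $T$, Lemma 2.2 applies on $B_h$ with $\delta=C\rho_*\log(1/h)$. Thus on $B_h$ the function $u$ is within
$$Ch^2/r_*+Cr_*\rho_*\log(1/h)\le Ch^{15/11}\log(1/h)$$
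of a linear function of slope one. Scaling back gives $\mathcal B(x,\ell)\le Cw(x)h^{12/11}\log^3(1/h)$, which implies (7.3). ∎

## 8. Proof of Theorem 2

Fix $p<\infty$. Let $\Lambda$ be the supremum of $\int_{B_1}\mathcal E$ over $p$-harmonic functions in $B_{10}$ with $|Du|\le1$. It is finite by (6.4). Scaling and covering give $\mu\le1+C\Lambda$.

In Proposition 6.3, use Proposition 7.1 for $\ell\le\ell_1$ and $\mathcal B\le C$ for $\ell>\ell_1$. This gives
$$\Lambda\le C(1+\Lambda)^{1/2}+C\ell_1^{1/13}(1+\Lambda)+C/\ell_1 .$$
A small absolute $\ell_1$ yields $\Lambda\le C$. By scaling, covering and Lemma 6.1,
$$\int_{B_r}\Big(|D\sqrt w|^2+(p-2)|\nu\cdot D\sqrt w|^2\Big)=\frac14\int_{B_r}\mathcal E\le\frac C{r^2}\int_{B_{2r}}w.\tag{8.1}$$
This proves the theorem for finite $p$.

Let $u$ be $\infty$-harmonic, and let $u_p$ be $p$-harmonic in an interior ball with boundary values $u$. Then $u_p\to u$ uniformly [BDM, J]. The gradients are locally uniformly bounded by Lemma 6.1.

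Second differences at scale $\ell$ are at most $4\ell\beta$, and $\beta^3\le C\mathcal B$ when $|Du_p|\le1$. Proposition 7.1 therefore bounds $u_p$ locally in the Besov space $B^{1+14/39}_{3,\infty}$, uniformly in $p$. By compact embedding, $Du_p\to Du$ in $L^3_{\rm loc}$, and hence in $L^s_{\rm loc}$ for every $s<\infty$.

By (8.1), $|Du_p|^{1/2}\to|Du|^{1/2}$ weakly in $W^{1,2}_{\rm loc}$, and the estimate passes to the limit. Also by (8.1), $Du_p\cdot D|Du_p|^{1/2}\to0$ in $L^2_{\rm loc}$. The first factor converges strongly and the second weakly, so $Du\cdot D|Du|^{1/2}=0$ almost everywhere. The chain rule gives $Du\cdot D|Du|=0$. ∎
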